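# Sparse principal component analysis with no loss in value for nonnegatively coupled variables

Claude

*Autonomous unpublished manuscript*

**Abstract.** Sparse PCA asks for the $k\times k$ principal submatrix with the largest leading eigenvalue. The problem is NP-hard already for nonnegative matrices, and existing worst-case algorithms lose part of the optimal value even when they may select more than $k$ variables. We show that the loss is unnecessary when the off-diagonal entries are nonnegative. For every fixed $\eta>0$, a deterministic polynomial-time algorithm selects $O(k^{2+\eta})$ variables whose leading eigenvalue is at least the exact optimum over all sets of $k$ variables. The support bound does not depend on the dimension, an eigengap or the sizes of the entries. Under the Dense versus Random conjecture, the exponent 2 cannot be lowered. The same method matches the smallest Dirichlet eigenvalue over $k$-vertex sets of a weighted graph, and gives a sparsity bound free of the condition number for Stieltjes quadratic programs.

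## 1 Introduction

Sparse principal component analysis (PCA) looks for a direction of large variance that involves few variables. For a symmetric $M\in\mathbb R^{d\times d}$ and a nonempty $S\subseteq[d]$, let $\lambda(S)$ be the largest eigenvalue of the principal submatrix $M_S$. The optimal value at sparsity $k$ is
$$
\lambda_k=\max_{\|u\|_2=1,\ \|u\|_0\le k}u^\top Mu=\max_{1\le |S|\le k}\lambda(S).\tag{1.1}
$$
We study (1.1) when $M_{ij}\ge0$ for all $i\ne j$. This class contains covariance matrices of positively correlated variables, second-moment matrices of nonnegative data, adjacency matrices and negated graph Laplacians. Problem (1.1) is NP-hard on this class, since it contains the clique problem (Magdon-Ismail, 2017). A natural relaxation is to let an algorithm select $K>k$ variables. How large must $K$ be before a polynomial-time algorithm can reach the value $\lambda_k$?

Guarantees for the truncated power method require a leading eigenvector that is sparse, up to a perturbation of the matrix (Yuan and Zhang, 2013; Kumar et al., 2026). Chin et al. (2026) find exact supports by graph search, in time whose exponent grows with the sparsity. For arbitrary positive semidefinite matrices, Iakovidis and Pensia (2026) find a $k^{O(m)}$-sparse unit vector of value $k^{-1/(2m)}\lambda_k$ for any integer $m\ge1$. Their bound needs sparsity $k^{O(\log k)}$ to reach a constant fraction of $\lambda_k$.

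More is known for graphs. The pruned growth process of Andersen (2007) competes with a dense $k$-vertex subgraph using $O(\Delta k^2)$ vertices, where $\Delta$ is the maximum degree, and loses a factor $O(\log d)$. Raghavendra et al. (2010) approximate the spectral profile within a logarithmic factor. Oveis Gharan and Trevisan (2012) and Kwok and Lau (2012) compete with a set of volume $k$ and conductance $\phi$ by finding one of volume $O(k^{1+\eta})$ and conductance $O(\sqrt{\phi/\eta})$. To our knowledge, no polynomial-time method was known to reach $\lambda_k$ itself with a support polynomial in $k$.

This paper determines the exponent of $k$ that is needed. There are three contributions.

1. We give a deterministic polynomial-time algorithm that returns a set $S$ with $|S|=O(k^{2+\eta})$ and $\lambda(S)\ge\lambda_k$.
2. Under the Dense versus Random conjecture, we show that $k^{2-\delta}$ variables do not suffice for any $\delta>0$.
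3. We obtain the same lossless guarantee for Dirichlet eigenvalues of graphs and for sparse Stieltjes quadratic programs.

Section 2 describes the algorithm and Section 3 states its guarantees. Section 4 treats the two extensions, and Section 5 discusses the limits of the results. All proofs are in the appendices.

## 2 Sparse PCA via recursive growth

### 2.1 Critical sets

Fix a target $t$ and put $H=tI-M$. Then $\lambda(S)\ge t$ exactly when $H_S$ is not positive definite. From now on, $H$ is any symmetric matrix with nonpositive off-diagonal entries. We call $S$ *critical* if $H_S$ is not positive definite. Every superset of a critical set is critical, and the task is to find a small critical set.

For a noncritical set $S$ and $x\in S$, define
$$
\sigma_x(S)=\min\{u^\top Hu:\ \operatorname{supp}u\subseteq S,\ u_x=1\}=\frac1{(H_S^{-1})_{xx}}>0 .
$$
This number is nonincreasing in $S$, and we use its decrease to measure progress.

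An *excursion from $x$ in $S$* is a sequence $x=v_0,v_1,\dots,v_m,v_{m+1}=x$ with $m\ge1$, with $v_1,\dots,v_m\in S\setminus\{x\}$, and with consecutive terms distinct. Its weight is
$$
\prod_{i=0}^m|H_{v_iv_{i+1}}|\Big/\prod_{i=1}^mH_{v_iv_i}.
$$

**Proposition 2.1.** *If $S$ is noncritical, then $H_{xx}-\sigma_x(S)$ is the total weight of the excursions from $x$ in $S$.*

All weights are nonnegative. Hence variables selected by mistake never reduce the benefit of adding the right ones later. This is the known supermodularity of Stieltjes quadratic problems; see Atamtürk and Gómez (2018).

### 2.2 The algorithm

Adding one variable at a time is not enough. The optimal support may consist of two tightly coupled groups joined by an arbitrarily weak link. Seen from one group, the other may offer almost no benefit until it has been added in full. We therefore build a library of sets, level by level, and add whole library members according to their benefit per variable. This rule follows the recursive greedy method of Charikar et al. (1999).

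Fix $\eta\in(0,1]$ and set
$$
w=\lceil14/\eta\rceil,\qquad L=2^w,\qquad \Gamma=2^{14}L^2,\qquad q=5L^3,\qquad Q=5L^{3+3w}.
$$
Note that $\Gamma\le L^{2+\eta}$. To *examine* a set means to test whether it is critical. If it is, the whole computation stops and returns that set. Ties are broken by any fixed rule.

**Algorithm 1: growth from several roots.** The input is a set of roots $X$, a seed $S\supseteq X$, a library $\mathcal F$ of nonempty sets and a number of rounds $n$.

1. Give every root credit 0.
2. Initially, and after every change of $S$, examine $S$ and all sets $S\cup A$ with $A\in\mathcal F$. Then let the *proposal* of each root $r$ be a set $A\in\mathcal F$, $A\not\subseteq S$, that maximizes
$$\frac{\sigma_r(S)-\sigma_r(S\cup A)}{|A|}.$$
If every member of $\mathcal F$ lies in $S$, there is no proposal.
3. In each of the $n$ rounds, first add 1 to the credit of every root. Then, while some root has a proposal $A$ and credit at least $|A|$, subtract $|A|$ from its credit and replace $S$ by $S\cup A$.
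4. Return $S$.

**Algorithm 2: search for a critical set.** The input is $H$ and $k\le d$.

1. Set $S_0(x)=\{x\}$ for all $x\in[d]$.
2. For $\ell=1,\dots,\ell_*=\max\{1,\lceil\log_Lk\rceil\}$, do the following.
   - Let $\mathcal F_\ell=\{S_i(x):i<\ell,\ x\in[d]\}$.
   - Consider every union $S$ of at most $Q$ members of $\mathcal F_\ell$ with $|S|\le\Gamma^\ell/2$, and every nonempty $X\subseteq S$ with $|X|\le q$. Run Algorithm 1 on $X$, $S$ and $\mathcal F_\ell$ for $\lfloor\Gamma^\ell/(2q)\rfloor$ rounds. Call the outputs the *candidates* of level $\ell$.
   - Examine the union of every two candidates.
   - For each $x$, let $S_\ell(x)$ minimize $\sigma_x$ among the candidates that contain $x$.
3. Report failure.

**Proposition 2.2.** *Every $S_\ell(x)$ has at most $\Gamma^\ell$ elements, and every examined set has at most $2\Gamma k^{2+\eta}$ elements. For fixed $\eta$ and rational $H$, Algorithm 2 runs in time polynomial in the bit length of $H$.*

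## 3 Worst-case guarantees

Write $c_\eta=2\Gamma$. The main result is that Algorithm 2 cannot fail when a small critical set exists.

**Theorem 3.1.** *Let $H$ be symmetric with nonpositive off-diagonal entries. If $H$ has a critical set of size at most $k$, then Algorithm 2 returns a critical set of size at most $c_\eta k^{2+\eta}$.*

The proof turns the unknown critical set into an electrical network. We follow the capacity between each root and the part of the network that has not been selected, and repeatedly halve an upper bound on it. The number of halvings is not bounded in terms of $k$. A packing argument in the resistance metric shows that their total cost is.

Theorem 3.1 involves no accuracy parameter, so bisection on $t$ reaches the optimum exactly.

**Theorem 3.2.** *Fix $\eta\in(0,1]$. There is a deterministic polynomial-time algorithm that, given $k$ and a rational symmetric $M$ with nonnegative off-diagonal entries, returns a set $S$ with*
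$$
|S|\le c_\eta k^{2+\eta}\qquad\text{and}\qquad\lambda(S)\ge\lambda_k .
$$

For the lower bound we use the Dense versus Random conjecture (Bhaskara et al., 2010; Chlamtáč et al., 2012).

**Assumption 3.3.** Let $0<\beta<\alpha<1$ and $0<\gamma\le1/2$ be constants, and let $k=\lfloor d^\gamma\rfloor$. No randomized polynomial-time algorithm does both of the following:

- It accepts, with probability at least $2/3$, every $d$-vertex graph that has a $k$-vertex subgraph of average degree at least $k^\beta$.
- It rejects the random graph $G(d,d^{\alpha-1})$ with probability $1-o(1)$.

**Theorem 3.4.** *Let $\delta\in(0,1)$. Under Assumption 3.3, no polynomial-time algorithm returns, for every adjacency matrix and all large $k$, a set $S$ with $|S|\le k^{2-\delta}$ and $\lambda(S)\ge k^{-\delta/8}\lambda_k$.*

Adding a multiple of the identity does not affect the inequality $\lambda(S)\ge\lambda_k$. Thus, under Assumption 3.3, the exponent 2 in Theorem 3.2 is optimal even for positive semidefinite matrices with nonnegative entries.

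### 3.1 A fast procedure when a small loss is allowed

If a relative loss $\varepsilon$ is acceptable, single-variable steps suffice. The following procedure is in the spirit of Andersen (2007) and of greedy sparse approximation (Natarajan, 1995). Let $\mathbf 1_x$ denote the $x$th coordinate vector.

**Proposition 3.5.** *Let $M$ be symmetric and entrywise nonnegative, let $0<t\le\lambda_k$, and let $0<\varepsilon<1$. Given $x\in[d]$, start from $u=0$ and repeat the following step $\lfloor k^2/\varepsilon\rfloor+1$ times: find a largest coordinate $y$ of $\mathbf 1_x-(tI-M)u$, and increase $u_y$ by $1/(kt)$. For at least one $x$, the result satisfies $u^\top Mu>(1-\varepsilon)t\|u\|_2^2$.*

The support bound here diverges as $\varepsilon\to0$. The recursion in Algorithm 2 removes that dependence.

## 4 Graph profiles and sparse quadratic programs

Consider a graph with nonnegative rational edge weights, Laplacian $\mathcal L$ and positive diagonal degree matrix $B$. The Dirichlet eigenvalue of a vertex set $S$ is
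$$
\mu(S)=\min\{u^\top\mathcal Lu/u^\top Bu:\ u\ne0,\ \operatorname{supp}u\subseteq S\}.
$$
For a regular graph, $\min_{|T|\le k}\mu(T)$ is the spectral profile at size $k$.

**Corollary 4.1.** *In deterministic polynomial time one can find $S$ with $|S|\le c_\eta k^{2+\eta}$ and $\mu(S)\le\min_{|T|\le k}\mu(T)$.*

Next let $P$ be a Stieltjes matrix, that is, positive definite with nonpositive off-diagonal entries. Let $b\ge0$ and $F(u)=u^\top Pu-2b^\top u$. General greedy and thresholding guarantees for minimizing $F$ use a sparsity proportional to $k$ times a restricted condition number (Shalev-Shwartz et al., 2010; Axiotis and Sviridenko, 2021). For this class, the condition number can be eliminated.

**Corollary 4.2.** *For rational $P$ and $b$, in deterministic polynomial time one can find $u$ with $\|u\|_0\le c_\eta(k+1)^{2+\eta}$ and $F(u)\le\min_{\|v\|_0\le k}F(v)$.*

## 5 Discussions

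For nonnegatively coupled variables, slightly more than $k^2$ variables are enough to match the best $k$ variables in polynomial time. This upper bound is unconditional, while its optimality rests on Assumption 3.3.

The exponent in the running time of Algorithm 2 is $2^{O(1/\eta^2)}$, so Proposition 3.5 is the procedure to use in computation. We do not know whether $\eta$ can be removed from Theorem 3.2.

The sign condition is essential to our proof, because excursions can cancel without it. For general positive semidefinite matrices, we do not improve the bound $k^{O(\log k)}$ of Iakovidis and Pensia (2026).

---

# Supplement

Appendix A states the facts about electrical networks that we need, and Appendix B states the lemmas about the algorithm. The results of the main text are proved in Appendix C. Appendices D and E prove the statements of Appendices B and A, respectively.

## A Supporting Propositions and Lemmas

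Consider a finite connected network on $U\cup\{g\}$ with symmetric conductances $c_{yz}\ge0$. We call $g$ the ground. Put
$$
\mathcal E(f,f')=\sum_{\{y,z\}}c_{yz}(f(y)-f(z))(f'(y)-f'(z)),\qquad\mathcal E(f)=\mathcal E(f,f).
$$
The effective resistance is defined by $R(y,y)=0$ and, for $y\ne z$,
$$
1/R(y,z)=\min\{\mathcal E(f):f(y)=1,\ f(z)=0\}.
$$
Hence every $f$ satisfies
$$
(f(y)-f(z))^2\le R(y,z)\,\mathcal E(f).\tag{A.1}
$$

We use three classical facts (Foster, 1949; Lyons and Peres, 2016).

- $R$ is a metric. We write $\operatorname{dist}(z,Y)=\min_{y\in Y}R(z,y)$.
- An energy minimizer with prescribed values in $[0,1]$ takes all its values in $[0,1]$.
- Minimizing out the vertices outside a set $W$ gives a network on $W$ with conductances $\tilde c\ge0$ and the same effective resistances. By Foster's theorem, $\sum_{\{y,z\}\subseteq W}\tilde c_{yz}R(y,z)=|W|-1$.

For $x\in V\subseteq U$, define the capacity
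$$
C_x(V)=\min\{\mathcal E(f):f(x)=1,\ f=0\text{ outside }V\}.
$$
It is nonincreasing in $V$. Write $\kappa_x=C_x(U)=1/R(x,g)$.

**Proposition A.1.** *Let $y\in V\subseteq U$.*

*(1) If $z\in U\setminus V$, then $C_y(V)R(y,z)\ge1$.*

*(2) For $r\in U\setminus\{y\}$, there is an $f\ge0$ supported in $V\setminus\{r\}$ with $f(y)=1$ and $\mathcal E(f)\le C_y(V)+1/R(r,y)$.*

**Proposition A.2.** *Let $h$ attain $C_x(V)$. For $z\in(U\cup\{g\})\setminus V$, define the flux $\varphi(z)=\sum_{y\in V}c_{yz}h(y)\ge0$, and put $\varphi=0$ on $V$.*

*(1) We have $\sum_z\varphi(z)=C_x(V)$. For every $f$,*
$$\mathcal E(h,f)=f(x)C_x(V)-\sum_z\varphi(z)f(z).$$

*(2) The total flux into $\{z:R(z,g)\le1/(4\kappa_x)\}$ is at most $2\kappa_x$.*

The next lemma says that, once a few vertices are marked, every vertex far from the marks lies in a small set of small capacity.

**Lemma A.3.** *For every $s\ge1$ there is a set $Y\subseteq U$ with $|Y|\le2|U|/s$ and the following property. Each $z\in U\setminus Y$ lies in a set $V\subseteq U$ with*
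$$
|V|\le s\qquad\text{and}\qquad C_z(V)\le\frac{16}{\operatorname{dist}(z,Y\cup\{g\})}.
$$

## B Technical Lemmas

In this appendix and in Appendix D, suppose that a critical set of size at most $k$ exists and that Algorithm 2 nevertheless reports failure. In particular, every examined set is noncritical.

Let $T$ be an inclusion-minimal critical set with $|T|\le k$. The graph of nonzero off-diagonal entries of $H_T$ is connected, since otherwise one of its components would be critical. By the Perron–Frobenius theorem, the smallest eigenvalue $-a\le0$ of $H_T$ has an eigenvector $\xi>0$. For $\omega>0$, put
$$
H^*=H_T+(a+\omega)I .
$$
This matrix is positive definite, and $H^*\xi=\omega\xi$.

Define a network on $T\cup\{g\}$ by $c_{yz}=-H_{yz}\xi_y\xi_z$ for distinct $y,z\in T$, and $c_{zg}=\omega\xi_z^2$. This is the usual ground-state transform. The eigenvector equation gives $\xi_z^2H^*_{zz}=c_{zg}+\sum_{y\in T\setminus\{z\}}c_{yz}$. Therefore
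$$
\mathcal E(f)=(\xi f)^\top H^*(\xi f)\qquad\text{whenever }f(g)=0,\tag{B.1}
$$
where $\xi f$ is the entrywise product on $T$. Capacities below refer to this network. The algorithm does not depend on $T$, $\xi$ or $\omega$, and the lemmas hold for every $\omega>0$.

**Lemma B.1.** *Let $x\in U\subseteq T$ and $x\in S\subseteq S'\subseteq[d]$, with $S'$ noncritical. Then*
$$
\xi_x^2\sigma_x(S)\le C_x(S\cap U),\tag{B.2}
$$
$$
\xi_x^2\big(\sigma_x(S)-\sigma_x(S')\big)\ge C_x(S\cap U)-C_x(S'\cap U).\tag{B.3}
$$

Call level $\ell$ *accurate* if
$$
C_x(S_\ell(x)\cap U)\le16\,C_x(U)\qquad\text{for all }x\in U\subseteq T\text{ with }|U|\le L^\ell .
$$

**Lemma B.2.** *Let $1\le\ell\le\ell_*$, and suppose that all levels below $\ell$ are accurate. If $x\in U\subseteq T$ and $|U|\le L^\ell$, then some candidate $S^*\ni x$ of level $\ell$ satisfies $C_x(S^*\cap U)\le8\,C_x(U)$.*

**Lemma B.3.** *All levels $0,\dots,\ell_*$ are accurate.*

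## C Proofs of main Theorems, Propositions and Corollaries

### C.1 Proof of Theorem 3.1

The size bound is in Proposition 2.2. Suppose that the algorithm fails, and use the notation of Appendix B. Fix $x\in T$. Since $|T|\le L^{\ell_*}$, Lemma B.3 and the test function $\mathbf 1_T$ give
$$
C_x(S_{\ell_*}(x)\cap T)\le16\,C_x(T)\le16\,\omega\|\xi\|_2^2 .
$$
Now let $V$ be a proper subset of $T$ that contains $x$. Because $T$ is connected, $C_x(V)$ is bounded below by a positive number independent of $\omega$. Letting $\omega\to0$ shows that $T\subseteq S_{\ell_*}(x)$. Thus $S_{\ell_*}(x)$ is critical. It was examined, which contradicts failure. ∎

### C.2 Proof of Theorem 3.2 and Corollary 4.1

We treat both statements by allowing a positive diagonal rational matrix $B$ and setting
$$
\lambda(S)=\max\{u^\top Mu/u^\top Bu:\ u\ne0,\ \operatorname{supp}u\subseteq S\}.
$$
Theorem 3.2 is the case $B=I$, and Corollary 4.1 is the case $M=-\mathcal L$. After multiplying $M$ by a positive integer of polynomial bit length, we may assume that $N=B^{-1}M$ has integer entries. Let $\Lambda\ge1$ be an integer bound, of polynomial bit length, on its absolute row sums. Each $\lambda(S)$ is an eigenvalue of $N_S$ and lies in $[-\Lambda,\Lambda]$.

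The difference $\lambda(S)-\lambda(S')$ is an eigenvalue of the integer matrix $N_S\otimes I-I\otimes N_{S'}$. This matrix has order at most $d^2$, and its eigenvalues have modulus at most $2\Lambda$. The product of its nonzero eigenvalues is a nonzero integer. Hence distinct values of $\lambda(\cdot)$ differ by at least $\zeta=(2\Lambda)^{-d^2}$.

We maintain numbers $t_-<t_+$ and a set $S$ such that $\lambda(S)\ge t_-$ and $\lambda_k<t_+$. Start with $t_-=-\Lambda$, $t_+=\Lambda+1$ and $S=\{1\}$. At the midpoint $t$, run Algorithm 2 on $H=tB-M$.

- If it returns a set, store that set as $S$ and put $t_-=t$.
- If it fails, then $\lambda_k<t$ by Theorem 3.1, and we put $t_+=t$.

After polynomially many steps, $t_+-t_-<\zeta$. Then $\lambda_k<\lambda(S)+\zeta$, and so $\lambda_k\le\lambda(S)$. ∎

### C.3 Proof of Theorem 3.4

Take $\alpha=1-\delta/8$, $\beta=1-\delta/4$ and $\gamma=\delta/16$. Put $K=k^{2-\delta}$. The edge probability $\pi=d^{-\delta/8}$ satisfies $K\pi\le1$.

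For $s\le K$ and large $d$, the probability that some $s$ vertices of $G(d,\pi)$ span at least $3s\ln d$ edges is at most
$$
d^s\Big(\frac{e\,s^2\pi/2}{3s\ln d}\Big)^{3s\ln d}\le d^{-2s}.
$$
So, with probability $1-o(1)$, every subgraph on at most $K$ vertices has a vertex of degree at most $6\ln d$. Each such subgraph then has an orientation with outdegrees at most $6\ln d$. Its adjacency matrix is $N+N^\top$, where $N$ has row sums at most $6\ln d$ and column sums at most $K$. Therefore every $S$ with $|S|\le K$ satisfies
$$
\lambda(S)\le2\sqrt{6K\ln d}=o(k^{1-3\delta/8}).
$$

In the dense case, $\lambda_k\ge k^\beta$. The supposed algorithm would then return a set of size at most $K$ with $\lambda(S)\ge k^{1-3\delta/8}$. Testing for this outcome contradicts Assumption 3.3. ∎

### C.4 Proof of Proposition 2.1

The case $S=\{x\}$ is immediate. Otherwise write $H_{S\setminus\{x\}}=D-N$, with $D$ diagonal and $N\ge0$ of zero diagonal. Positive definiteness gives $D\succ0$ and $\lambda_{\max}(D^{-1/2}ND^{-1/2})<1$. The latter matrix is nonnegative, so its spectral radius is below 1. Hence
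$$
(D-N)^{-1}=\sum_{i\ge0}D^{-1}(ND^{-1})^i .
$$
Let $v\ge0$ be the negative of column $x$ of $H$, restricted to $S\setminus\{x\}$. The Schur complement formula gives $\sigma_x(S)=H_{xx}-v^\top(D-N)^{-1}v$. Expanding the series gives the sum over excursions. ∎

### C.5 Proof of Proposition 2.2

A seed at level $\ell$ has at most $\Gamma^\ell/2$ elements, and its roots receive at most $\Gamma^\ell/2$ credits in total. The growing set therefore never has more than $\Gamma^\ell$ elements. Every examined set is a union of at most two sets of size at most $\Gamma^{\ell_*}$, and
$$
\Gamma^{\ell_*}\le\Gamma^{1+\log_Lk}\le\Gamma k^{2+\eta}.
$$
Each level makes at most $(d+1)^q(d\ell_*+1)^Q$ calls to Algorithm 1. Each call has at most $\Gamma k^3$ rounds and changes $S$ at most $d$ times. All tests and all values of $\sigma$ are obtained by exact rational linear algebra on principal submatrices of $H$. ∎

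### C.6 Proof of Proposition 3.5

Let $\xi\ge0$ be a leading eigenvector of an optimal submatrix, extended by zeros. Then $M\xi\ge t\xi$ entrywise. Let $x$ be a largest coordinate of $\xi$. For every $u\ge0$, the residual $v=\mathbf 1_x-(tI-M)u$ satisfies $\xi^\top v\ge\xi_x$. Hence
$$
\max_yv_y\ge\xi_x/\|\xi\|_1\ge1/k .
$$
Put $G(u)=2u_x-u^\top(tI-M)u$. A step at a largest coordinate $y$ of $v$ increases $G$ by
$$
\frac{2v_y}{kt}-\frac{t-M_{yy}}{k^2t^2}\ge\frac1{k^2t}.
$$
At the end, $G(u)>1/(\varepsilon t)$. If we had $u^\top Mu\le(1-\varepsilon)t\|u\|_2^2$, then $G(u)\le2\|u\|_2-\varepsilon t\|u\|_2^2\le1/(\varepsilon t)$, a contradiction. ∎

### C.7 Proof of Corollary 4.2

The minimum of $F$ over vectors supported in $S$ is $-v(S)$, where $v(S)=b_S^\top P_S^{-1}b_S$ and $v(\emptyset)=0$. For $t>0$, add an index 0 and put
$$
H=\begin{pmatrix}t&-b^\top\\-b&P\end{pmatrix}.
$$
Every critical set contains 0, and $\{0\}\cup S$ is critical exactly when $v(S)\ge t$.

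The numbers $v(S)$ lie in $[0,v([d])]$ and are rationals of uniformly polynomial bit length. Distinct values therefore differ by at least $2^{-m}$, with $m$ polynomial in the input length. Bisection as in Section C.2, with $k+1$ in place of $k$, gives a set $S$ of the required size with $v(S)\ge\max_{|T|\le k}v(T)$. Return $P_S^{-1}b_S$, extended by zeros. ∎

## D Proofs of Technical Lemmas

### D.1 Proof of Lemma B.1

Define $\sigma^*$ from $H^*$ in the same way as $\sigma$ is defined from $H$. By (B.1), $C_x(V)=\xi_x^2\sigma_x^*(V)$ for $x\in V\subseteq T$. Since $H_T\preceq H^*$,
$$
\sigma_x(S)\le\sigma_x(S\cap U)\le\sigma_x^*(S\cap U).
$$
This proves (B.2).

By Proposition 2.1, $\sigma_x^*(S\cap U)-\sigma_x^*(S'\cap U)$ is the total $H^*$-weight of the excursions in $S'\cap U$ that leave $S$. Each of them is also an excursion in $S'$ that leaves $S$. Its $H$-weight is at least its $H^*$-weight, because only the diagonal was increased. All other excursions have nonnegative weight. A second use of Proposition 2.1 gives (B.3). ∎

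### D.2 Proof of Lemma B.2

If $\ell\le3$, then $|U|\le\min\{Q,\Gamma^\ell/2\}$. So $U$ itself is a seed with root $x$, and the resulting candidate contains $U$. Assume from now on that $\ell\ge4$.

Merge $T\setminus U$ into the ground. This does not change $C_y(V)$ for $y\in V\subseteq U$. Below, $R$, $\operatorname{dist}$ and $\kappa$ refer to the merged network on $U\cup\{g\}$.

**Step 1: choice of roots and seed.** For $0\le j\le\ell-3$, let $Y_j$ be given by Lemma A.3 with $s=L^{\ell-3-j}$, and put
$$
X_j=\{x\}\cup Y_0\cup\dots\cup Y_j .
$$
Also put $X_{\ell-2}=U$. Since $|Y_j|\le2L^{3+j}$,
$$
|X_j|\le5L^{3+j}\qquad(0\le j\le\ell-2).\tag{D.1}
$$
Write $D_j(z)=\operatorname{dist}(z,X_j\cup\{g\})$. For $y\in U\setminus X_0$, let $j(y)\ge1$ be the first index $j$ with $y\in X_j$. Define
$$
D(y)=D_{j(y)-1}(y)>0,\qquad A_y=S_{\ell-2-j(y)}(y)\in\mathcal F_\ell .
$$
By the choice of $Y_{j(y)-1}$, the vertex $y$ lies in a set $V_y\subseteq U$ with $|V_y|\le L^{\ell-2-j(y)}$ and $C_y(V_y)\le16/D(y)$. Level $\ell-2-j(y)$ is accurate. Together with Proposition 2.2, this gives
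$$
C_y(A_y\cap U)\le C_y(A_y\cap V_y)\le\frac{256}{D(y)},\qquad|A_y|\le\Gamma^{\ell-2-j(y)}.\tag{D.2}
$$

Take the roots $X_0$ and the seed
$$
X_0\cup\bigcup_{y:\ j(y)\le3w}A_y .
$$
By (D.1), there are at most $q$ roots, and the seed is a union of at most $Q$ library members. Its size is at most
$$
5L^3+\sum_{j\ge1}5L^{3+j}\Gamma^{\ell-2-j}\le5L^3+10L^4\Gamma^{\ell-3}\le\Gamma^\ell/2 .
$$
So Algorithm 2 runs Algorithm 1 on this pair. Let $S$ denote the current set in that run.

For $\rho\in\{2^i:i\in\mathbb Z\}$, consider the statement
$$
I(\rho):\qquad C_r(S\cap U)\le\max\{1/\rho,\ 8\kappa_r\}\quad\text{for all }r\in X_0 .
$$
Once true, it remains true as $S$ grows. It holds at the start for small $\rho$, and for large $\rho$ it implies the lemma. We bound the number of rounds needed to pass from $I(\rho)$ to $I(2\rho)$. Put
$$
\rho_j=2^{-12j}\rho/8,\qquad
\mathcal Y_\rho=\{y\in U\setminus X_0:\ j(y)>3w,\ D(y)\ge\rho_{j(y)-1}/2\},
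$$
$$
W_\rho=\sum_{y\in\mathcal Y_\rho}\sqrt{257\,|A_y|/D(y)} .
$$

**Step 2: a pending root has a good proposal.** Suppose that $I(\rho)$ holds. Call a root $r$ *pending* if
$$
C:=C_r(S\cap U)>\max\{1/(2\rho),\ 8\kappa_r\}.
$$
We claim that in this case $W_\rho>0$, and $r$ has a proposal $A$ with
$$
\xi_r^2\big(\sigma_r(S)-\sigma_r(S\cup A)\big)\ge\frac{|A|}{64\rho^2W_\rho^2}.\tag{D.3}
$$

By $I(\rho)$, we have $8\kappa_r<C\le1/\rho$. Let $h$ attain $C$, and let $\varphi$ be its flux. Put
$$
Z=\{z\in U\setminus S:\ R(z,g)>2\rho\}.
$$
Since $2\rho<1/(4\kappa_r)$, Proposition A.2 gives
$$
\sum_{z\in Z}\varphi(z)\ge C-2\kappa_r>\frac{3C}4>\frac1{4\rho}.\tag{D.4}
$$

Fix $z\in Z$. We first show that $D_0(z)>\rho_0$. Otherwise $R(z,r')\le\rho/8$ for some root $r'$. Proposition A.1(1) then gives $C_{r'}(S\cap U)\ge8/\rho$. By $I(\rho)$, it follows that $\kappa_{r'}\ge1/\rho$, that is, $R(r',g)\le\rho$. But then $R(z,g)\le9\rho/8$, which contradicts $z\in Z$.

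Since $D_{\ell-2}(z)=0$, there is a first index $j\ge1$ with $D_j(z)\le\rho_j$. Choose $y\in X_j\cup\{g\}$ with $R(y,z)\le\rho_j$. The triangle inequality gives
$$
D_{j-1}(y)>\rho_{j-1}-\rho_j\ge\rho_{j-1}/2 .
$$
Thus $y\notin X_{j-1}\cup\{g\}$. So $j(y)=j$, and
$$
R(y,z)\le2^{-11}D(y).\tag{D.5}
$$
By (D.2), (D.5) and Proposition A.1(1), we have $z\in A_y$. Since $z\notin S$, the set $A_y$ is not contained in the seed. Hence $j>3w$ and $y\in\mathcal Y_\rho$. We have shown that every $z\in Z$ satisfies (D.5) for some $y\in\mathcal Y_\rho$. The set $Z$ is nonempty by (D.4), so $W_\rho>0$.

For each $y\in\mathcal Y_\rho$ we have $R(r,y)\ge D(y)$, because $r\in X_0$. By Proposition A.1(2) and (D.2), there is an $f_y\ge0$ supported in $(A_y\cap U)\setminus\{r\}$ with
$$
f_y(y)=1,\qquad\mathcal E(f_y)\le257/D(y).
$$
If (D.5) holds, then (A.1) gives $(1-f_y(z))^2\le257/2048<1/4$. Therefore $\sum_{y\in\mathcal Y_\rho}f_y\ge1/2$ on $Z$.

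Put $\Phi_y=\sum_z\varphi(z)f_y(z)$. By (D.4), $\sum_{y\in\mathcal Y_\rho}\Phi_y\ge1/(8\rho)$. So some $y\in\mathcal Y_\rho$ satisfies
$$
\Phi_y\ge\frac{\sqrt{257\,|A_y|/D(y)}}{8\rho W_\rho}.
$$
For every real $\theta$, the function $h+\theta f_y$ equals 1 at $r$ and is supported in $(S\cup A_y)\cap U$. By Proposition A.2(1), its energy is $C-2\theta\Phi_y+\theta^2\mathcal E(f_y)$. Minimizing over $\theta$ gives
$$
C-C_r((S\cup A_y)\cap U)\ge\frac{\Phi_y^2D(y)}{257}\ge\frac{|A_y|}{64\rho^2W_\rho^2}.
$$
In particular, $A_y\not\subseteq S$. The set $S\cup A_y$ was examined, so it is noncritical, and (B.3) shows that $A_y$ satisfies (D.3). The proposal of $r$ has at least the same benefit per variable. This proves the claim.

**Step 3: the duration of one halving.** Put $b_\rho=64\rho W_\rho^2$. Suppose that $I(\rho)$ holds at the end of round $\tau$, where round 0 means the start of the run. Suppose that a root $r$ is pending at the end of round $\tau+n$, for some $n\ge0$. It was then pending throughout this interval.

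Let $m$ be the credit that $r$ spent in rounds $\tau+1,\dots,\tau+n$, and let $A$ be its current proposal. By (B.2), $\xi_r^2\sigma_r(S)\le1/\rho$ at the end of round $\tau$. This quantity never increases, and it would remain positive if $A$ were added. Applying (D.3) to each purchase of $r$ and to $A$ gives
$$
m+|A|<b_\rho .
$$
At the end of a round, $r$ cannot afford its proposal. Hence $n-m\le|A|-1$, and so $n+1<b_\rho$. This is impossible for $n=\lfloor b_\rho\rfloor$. Thus $I(2\rho)$ holds after at most $\lfloor b_\rho\rfloor$ further rounds.

**Step 4: summing over all scales.** Let $j(y)=j$. If $y\in\mathcal Y_\rho$, then $\rho\le2^{12j-8}D(y)$. Since $\rho$ ranges over powers of 2,
$$
\sum_{\rho:\ y\in\mathcal Y_\rho}\frac{257\rho}{D(y)}\le257\cdot2^{12j-7}\le4\cdot2^{12j}.
$$
Now use Minkowski's inequality, (D.1), (D.2) and $\sqrt\Gamma=2^7L$:
$$
\begin{aligned}
\Big(\sum_\rho\rho W_\rho^2\Big)^{1/2}
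&\le\sum_{y:\ j(y)>3w}2\cdot2^{6j(y)}\sqrt{|A_y|}\\
&\le\sum_{j>3w}10L^{3+j}\,2^{6j}\,\Gamma^{\ell/2-1}(2^7L)^{-j}\\
&=10L^3\,2^{-3w}\,\Gamma^{\ell/2-1}=10\,\Gamma^{\ell/2-1}.
\end{aligned}
$$
Since $\Gamma^2=2^{28}L^4$, it follows that
$$
\sum_\rho b_\rho\le6400\,\Gamma^{\ell-2}\le\frac{\Gamma^\ell}{10L^3}=\frac{\Gamma^\ell}{2q}.
$$
Hence $\sum_\rho\lfloor b_\rho\rfloor$ is at most the number of rounds in the run. By Step 3, the output $S^*$ satisfies $I(\rho)$ for every $\rho$. Since $x\in X_0$, we conclude that $C_x(S^*\cap U)\le8\kappa_x=8\,C_x(U)$. ∎

### D.3 Proof of Lemma B.3

Level 0 is accurate, since there $U=S_0(x)=\{x\}$. Suppose that all levels below $\ell$ are accurate. Let $x\in U\subseteq T$ with $|U|\le L^\ell$. Take $S^*$ from Lemma B.2, and write $S=S_\ell(x)$. By the choice of $S$ and by (B.2),
$$
\xi_x^2\sigma_x(S)\le\xi_x^2\sigma_x(S^*)\le8\,C_x(U).
$$
The union $S\cup S^*$ was examined, so it is noncritical and $\sigma_x(S\cup S^*)>0$. By (B.3),
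$$
C_x(S\cap U)\le C_x((S\cup S^*)\cap U)+\xi_x^2\sigma_x(S)\le16\,C_x(U).
$$
So level $\ell$ is accurate. ∎

## E Proofs of supporting Propositions and Lemmas

### E.1 Proof of Proposition A.1

Let $h$ attain $C_y(V)$. Part (1) is (A.1) applied to $h$.

For part (2), let $h'$ attain $1/R(y,r)$, with $h'(y)=1$ and $h'(r)=0$. Put $f=\min\{h,h'\}$. Both functions are nonnegative, so $f\ge0$ and $f$ vanishes outside $V\setminus\{r\}$. Also $f(y)=1$. On each edge, the absolute increment of $f$ is at most the larger of those of $h$ and $h'$. Hence $\mathcal E(f)\le\mathcal E(h)+\mathcal E(h')$. ∎

### E.2 Proof of Proposition A.2

Summation by parts gives
$$
\mathcal E(h,f)=\sum_zf(z)\sum_yc_{yz}(h(z)-h(y)).
$$
The inner sum is 0 on $V\setminus\{x\}$ and equals $-\varphi(z)$ outside $V$. Taking $f=h$ shows that it equals $C_x(V)$ at $x$. This gives the identity in (1), and $f\equiv1$ gives the total flux.

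For (2), let $h_U$ attain $\kappa_x=C_x(U)$. Its flux is supported at $g$, where $h$ vanishes. Part (1) for $h_U$ therefore gives $\mathcal E(h_U,h)=\kappa_x$. Part (1) for $h$ then gives
$$
\kappa_x=\sum_z\varphi(z)(1-h_U(z)).
$$
Every term is nonnegative. If $R(z,g)\le1/(4\kappa_x)$, then (A.1) gives $h_U(z)\le1/2$. The total flux into these vertices is thus at most $2\kappa_x$. ∎

### E.3 Proof of Lemma A.3

For $z\in U$, put
$$
\nu(z)=\min\{C_z(V):z\in V\subseteq U,\ |V|\le s\}>0 .
$$
Scan $U$ in nonincreasing order of $\nu$. Select $z$ if $R(z,y)>16/\nu(z)$ for $y=g$ and for every previously selected $y$. Let $Y$ be the selected set. Every $z\in U\setminus Y$ has $\operatorname{dist}(z,Y\cup\{g\})\le16/\nu(z)$, which is the required property. It remains to bound $N=|Y|$, and we may assume $N\ge1$.

For $y\in Y$ and any other $y'\in Y\cup\{g\}$, we have $R(y,y')>16/\nu(y)$. If $y'$ is the ground or was selected before $y$, this is the selection rule for $y$. Otherwise it follows from the rule for $y'$, because $\nu(y')\le\nu(y)$.

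Let $h_y$ minimize the energy among functions equal to 1 at $y$ and to 0 on $(Y\cup\{g\})\setminus\{y\}$. In the reduced network on $Y\cup\{g\}$, we have $\mathcal E(h_y)=\sum_{y'\ne y}\tilde c_{yy'}$. Foster's theorem gives
$$
\sum_{y\in Y}\frac{16\,\mathcal E(h_y)}{\nu(y)}\le\sum_{y\in Y}\sum_{y'\ne y}\tilde c_{yy'}R(y,y')\le2N .
$$
So at least $N/2$ of the vertices $y\in Y$ satisfy $\mathcal E(h_y)<\nu(y)/4$.

For such a vertex, let $V_y=\{z:h_y(z)>1/2\}\subseteq U$. The test function $(2h_y-1)_+$ shows that
$$
C_y(V_y)\le4\,\mathcal E(h_y)<\nu(y).
$$
By the definition of $\nu$, this forces $|V_y|>s$.

Finally, $\sum_{y\in Y}h_y$ is the energy minimizer with value 1 on $Y$ and 0 at $g$. It is therefore at most 1 everywhere, so the sets $V_y$ are disjoint. It follows that $sN/2\le|U|$. ∎
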